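\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumerate}

\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{corollary}{Corollary}

\newcommand{\MM}{\mathbb{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Minors and circuits of almost all matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mayhew, Newman, Welsh, and Whittle conjectured that each sparse paving matroid is a minor of almost every matroid. We prove this for the V\'amos matroid, for all sparse paving matroids with at most four circuit-hyperplanes, among them $M(K_4)$ and the whirl $\mathcal{W}^3$, and for all those whose circuit-hyperplanes form an acyclic family. In particular, almost every matroid is non-algebraic. The proof rests on a structure theorem for the non-bases, which also shows that almost every matroid $M$ has girth at least $r(M)-1$. The conjecture remains open in general.
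\end{abstract}

\maketitle

\section{Introduction}
It is easy to see that a large random graph contains any fixed graph, because the edges on a few vertices can be changed without affecting the others. The bases of a matroid cannot be changed so freely, and the corresponding question for matroids is much harder. Write $\MM_n$ for the set of matroids on $\{1,\ldots,n\}$. We say that {\em almost every} matroid has a certain property if the proportion of $\MM_n$ that has the property tends to 1 as $n\to\infty$. Mayhew, Newman, Welsh, and Whittle \cite{MNWW} proposed the following.

\begin{conjecture}\label{conj:minor}
If $N$ is a sparse paving matroid, then almost every matroid has an $N$-minor.
\end{conjecture}

Pendavingh and van der Pol proved the conjecture for $U_{2,k}$, $U_{3,6}$, $P_6$, $Q_6$ and $R_6$ in \cite{PvdP15a}, and for all uniform matroids in \cite{PvdP18}. Van der Pol \cite{vdP} showed that almost every matroid has at least one of $M(K_4)$ and $\mathcal{W}^3$ as a minor, without settling either case. For the analogous question about almost all {\em sparse paving} matroids, Critchlow \cite{Critchlow} treated $\mathcal{W}^3$ and those $N$ whose circuit-hyperplanes are disjoint or share $r(N)-2$ elements.

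The method of \cite{PvdP15a,vdP} is to show that the number of matroids without an $N$-minor is far below the lower bound $2^{\binom{n}{\lfloor n/2\rfloor}/n}$ on $|\MM_n|$ that comes from \cite{Knuth,GS}. This cannot work for $M(K_4)$: it was shown in \cite{PvdP15a} that for odd $n$, the matroids giving the lower bound have no $M(K_4)$-minor. The same paper exhibits an obstacle for the V\'amos matroid $V_8$, and poses a problem on $\mathcal{W}^3$ as a challenge.

We prove the conjecture for all three matroids. Call a family of sets {\em acyclic} if it can be ordered so that each member after the first meets the union of its predecessors in a subset of a single predecessor.

\begin{theorem}\label{thm:minor}
Let $N$ be a sparse paving matroid. Almost every matroid has an $N$-minor in each of the following cases:
\begin{enumerate}[(i)]
\item $N$ has at most four circuit-hyperplanes;
\item $N=V_8$;
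\item the circuit-hyperplanes of $N$ form an acyclic family, or $r(N)=3$ and all but one of them do.
\end{enumerate}
\end{theorem}

Case (i) includes every sparse paving matroid on at most six elements, and case (iii) includes the two infinite families of \cite{Critchlow}. All three cases follow from one criterion, Theorem \ref{thm:criterion}. The V\'amos matroid violates Ingleton's inequality and is not algebraic \cite{IM}, and both properties pass to any matroid that has it as a minor. We thus obtain a strengthening of Nelson's theorem \cite{Nelson} that almost every matroid is non-representable. Its second half was anticipated in \cite{NvdP}.

\begin{corollary}
Almost every matroid is not algebraic over any field, and violates Ingleton's inequality.
\end{corollary}

Our proof makes no use of an estimate for the number of matroids without an $N$-minor. In a typical matroid, we find all but one of the circuit-hyperplanes of $N$ in $2^{n-o(n)}$ places. We then insert the missing one, relaxing the non-bases that are in its way. The Insertion Lemma of Section \ref{sec:insert} shows that this loses a factor of at most $1.9^n$, so that the matroids with an $N$-minor greatly outnumber the others.

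To carry this out we need to know that non-bases can be relaxed locally. In Section \ref{sec:clusters}, we show that the non-bases of almost every matroid fall into small, mutually independent clusters. This has the following consequence.

\begin{theorem}\label{thm:girth}
In almost every matroid $M\in\MM_n$, each circuit has at least $r(M)-1$ elements, each hyperplane has at most $r(M)+1$ elements, and all but at most $\frac{\log^4 n}{n^2}\binom{n}{r(M)}$ non-bases are circuit-hyperplanes.
\end{theorem}

It is conjectured that almost every matroid is sparse paving \cite{MNWW}, which is the statement that both of the first two bounds can be replaced by $r(M)$. The best previous lower bound on the girth that we know of is $\Omega(\log n)$ \cite{PvdP18}, and we use it as a starting point. Theorem \ref{thm:girth} also shows that the proportion of non-bases among the $r(M)$-sets is $\Theta(1/n)$, where the upper bound of \cite{PvdP18} was $O(\log^3 n/n)$.

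Several ideas below come from earlier work. That a cluster of non-bases can be traded for any one of its members, and is therefore unlikely, is the idea behind the encoding in \cite{PvdP18}. Lemma \ref{lem:few} uses the procedure of Kleitman and Winston \cite{KW}, as adapted in \cite{BPvdP}, and a conditioning that is familiar from the occupancy method \cite{DJPR}. Critchlow \cite{Critchlow} finds minors by locating circuit-hyperplanes with a density argument and relaxing the unwanted ones.

Theorem \ref{thm:minor} is proved in Section \ref{sec:minors}. We do not prove Conjecture \ref{conj:minor} in full. In Section \ref{sec:final} we show that it holds for every $N$ among the sparse paving matroids of low rank, and explain where our method stops.

\section{Notation and preliminaries}
\subsection{General notation}
Logarithms have base 2, and $[n]:=\{1,\ldots,n\}$. Matroid terminology follows \cite{Oxley}. The set of rank-$r$ matroids in $\MM_n$ is $\MM_{n,r}$, and $m_{n,r}:=|\MM_{n,r}|$. A {\em non-basis} of a rank-$r$ matroid is a dependent $r$-set. The {\em girth} and {\em cogirth} are the sizes of a smallest circuit and a smallest cocircuit.

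\begin{theorem}[\cite{PvdP15b,PvdP18}]\label{thm:known}
There is a $c_0>0$ such that almost every $M\in\MM_n$ has rank $r$ with $|r-n/2|\le\sqrt n$, has girth and cogirth at least $c_0\log n$, and has at least $\frac{c_0}{n}\binom nr$ non-bases.
\end{theorem}

We call such matroids {\em ordinary}. Except in Section \ref{sec:low}, we assume that $n$ is large and $|r-n/2|\le\sqrt n$. Probabilities refer to a uniformly random $M\in\MM_{n,r}$, and all estimates are uniform in $r$. To prove that almost every matroid has some property, it suffices to show that $M$ is ordinary and lacks the property with probability $o(1)$.

\subsection{The Johnson graph}
The Johnson graph $J=J(n,r)$ has vertex set $V:=\binom{[n]}{r}$, and $X,Y\in V$ are adjacent if $|X\cap Y|=r-1$. We write $\partial X$ for the set of neighbours of $X$. Note that $|V|\ge 2^n/n$, and that $J$ is $n$-colourable \cite{GS}. Two non-adjacent vertices have at most four common neighbours.

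By a {\em clique} we always mean the set of $r$-supersets of an $(r-1)$-set or the set of $r$-subsets of an $(r+1)$-set. A clique has at least $\min\{r,n-r\}+1$ and at most $n$ vertices, and each vertex lies in $n$ cliques. Each edge lies in exactly two cliques, and two cliques share at most two vertices. Counting cliques of the first kind shows that a stable set has at most $|V|/(n-r+1)$ vertices. We fix linear orders on the vertices and on the cliques.

We will view $\partial X$ as the edge set of a complete bipartite graph on $n$ {\em nodes}, by identifying $X-x+y$ with the edge $xy$. The stable subsets of $\partial X$ then become matchings, and the cliques through $X$ become the stars at the nodes. A clique that avoids $X$ but meets $\partial X$ does so in two vertices, which form a path on three nodes.

\subsection{Matroids}
For $M\in\MM_{n,r}$, let $K=K(M)$ be the set of non-bases and $W=W(M)$ the set of circuit-hyperplanes. A {\em cluster} is the vertex set of a component of $J[K]$. The one-vertex clusters are exactly the circuit-hyperplanes.

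\begin{lemma}[{\cite[Section 1.2]{PvdP18}}]\label{lem:components}
A set $K\subseteq V$ is the set of non-bases of a matroid if and only if the same is true of the vertex set of each component of $J[K]$.
\end{lemma}

So we obtain a matroid whenever we remove a cluster from $K$, replace a cluster by a stable subset of it, or add to $K$ a stable set of bases that have no neighbour in $K$.

A clique is {\em full} if it is contained in $K$. Equivalently, its defining $(r-1)$-set is dependent, or its defining $(r+1)$-set is non-spanning. A non-basis is {\em deep} if it has rank at most $r-2$.

\begin{lemma}\label{lem:basic}
Let $M\in\MM_{n,r}$ and $X\in K$.
\begin{enumerate}[(a)]
\item Each edge of $J[K]$ lies in a full clique.
\item If the girth and cogirth are at least $g$, then each clique that is not full contains at least $g$ bases.
\item If $X$ is deep, then all cliques through $X$ are full. Otherwise $X$ contains a unique circuit $C$, avoids a unique cocircuit $D$, and lies in exactly $(r-|C|)+(n-r-|D|)$ full cliques.
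\item Suppose that $X$ lies in at most six full cliques, and let $Q$ be a clique through $X$. Then $Q$ has at most six deep vertices. If $Q$ is not full, then it has at most six non-bases other than $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is submodularity. For (b), the bases in a spanning $(r+1)$-set correspond to the elements of its circuit, and the other case is dual. The first claim of (c) is clear. For the second, $D$ is the complement of $\cl(X)$, the set $X-x$ is dependent if and only if $x\notin C$, and $X+y$ is non-spanning if and only if $y\notin D$. For (d), let $Q_Y$ be the other clique containing $X$ and $Y\in Q-X$. These cliques are distinct. The clique $Q_Y$ is full if $Y$ is deep, and by (a) also if $Y\in K$ and $Q$ is not full.
\end{proof}

In particular, a cluster with more than one vertex is the union of its full cliques.

\subsection{Two counting bounds}
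\begin{lemma}\label{lem:count}
A graph on $m$ vertices has at most $1.7^m$ induced matchings. If its maximum degree is less than an integer $D$, then it has at least $D^{\lfloor m/D\rfloor}$ stable sets.
\end{lemma}
\begin{proof}
Take a vertex of degree $d\ge1$, if there is one. By induction, at most $1.7^{m-1}$ induced matchings avoid it and at most $d\cdot1.7^{m-d-1}$ cover it. The first claim follows since $d\cdot 1.7^{-d}\le0.7$ for every integer $d\ge1$. For the second, put $j=\lfloor m/D\rfloor$. Choosing vertices one at a time gives at least $\prod_{i<j}(m-iD)\ge j!\,D^j$ ordered stable sets of size $j$.
\end{proof}

\section{\label{sec:clusters}Clusters of non-bases}
\subsection{Bases with few dependent neighbours}
Let $\Phi_j=\Phi_j(M)$ be the set of bases that have exactly $j$ neighbours in $K$, all of which are in $W$. By symmetry, $p_j:=\Pr[X\in\Phi_j]$ does not depend on $X\in V$.

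\begin{lemma}\label{lem:few}
We have $p_0=O(1/n)$, $p_1=O(\log^3n/n)$ and $p_2=O(n^{-1/4})$.
\end{lemma}
\begin{proof}
Adding $X$ to $K$ shows that $p_0=\Pr[X\in W]\le 1/(n-r+1)$.

Suppose that all non-bases in $\{X\}\cup\partial X$ are circuit-hyperplanes. Let $M_X$ arise by relaxing them, and view $G_X:=\Phi_0(M_X)\cap\partial X$ as a bipartite graph. Given $M_X$, the matroid $M$ is uniformly distributed over those obtained by adding to $K(M_X)$ either $X$ or a matching of $G_X$. Put $t=\lceil\log^2n\rceil$. If $G_X$ has a matching of size $t$, then there are at least $2^t$ such matroids, and at most $n^4$ of them have $X\in W\cup\Phi_2$. Hence
\begin{equation}\label{eq:rich}
\Pr[X\in W\cup\Phi_2\text{ and $G_X$ has a matching of size $t$}]\le n^42^{-t}\le n^{-10}.
\end{equation}
If $G_X$ has no such matching, then by K\H{o}nig's theorem it is covered by $t$ stars, and so $|G_X|\le tn$.

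To bound $p_1$, start with $A=V$ and $T=\emptyset$. While $|A|>8|V|/n$, {\em query} the first vertex of maximum degree in $J[A]$ and delete it from $A$. If it lies in $W$, also add it to $T$ and delete its neighbours from $A$. By the Cauchy--Schwarz inequality over the cliques of the first kind, the average degree of $J[A]$ is at least $r(n-r+1)|A|/|V|-r\ge n^2|A|/(10|V|)$. So each addition to $T$ multiplies $|A|$ by at most $1-n^2/(10|V|)$, and $|T|=O(|V|\log n/n^2)$.

Let $\Phi_1'$ consist of the vertices of $\Phi_1$ whose dependent neighbour is in $T$. For $X\in W$ we have $\Phi_1\cap\partial X\subseteq G_X$. So \eqref{eq:rich} gives $\EE|\Phi_1'|=O(|V|\log^3n/n)$. A vertex $Y\in\Phi_1\setminus\Phi_1'$ either remains in $A$ or is queried, and its dependent neighbour $X$ is never queried. If $Y$ is queried, let $M'$ have non-bases $K-X+Y$. The procedure runs identically for $M$ and $M'$ until it queries $Y$, so $X\in\Phi_1'(M')$. The map $(M,Y)\mapsto(M',X)$ is injective. Therefore $p_1|V|\le 8|V|/n+2\EE|\Phi_1'|$, as required.

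To bound $p_2$, put $L=n^{1/3}$. Call a clique {\em mobile} if it contains a circuit-hyperplane and at least $L/2$ vertices of $\Phi_1$. A vertex of $\Phi_1$ lies in at most two mobile cliques, so $X$ lies in a mobile clique with probability at most $4np_1/L$. Now condition on an $M_X$ for which $G_X$ has no matching of size $t$. If each star of $G_X$ has fewer than $L$ edges, then $|G_X|\le tL$, and the event $X\in\Phi_2$ is at most $(tL)^2$ times as likely as the event $X\in\Phi_0$. Otherwise, fix a clique $Q\ni X$ that contains at least $L$ members of $G_X$. A two-edge matching of $G_X$ either has an edge in $Q$ or can be extended by one. This maps the two-edge matchings injectively to matchings for which $Q$ is mobile, since at least $L-3$ vertices of $Q$ then lie in $\Phi_1$. Altogether,
$$p_2\le n^{-10}+(tL)^2p_0+4np_1/L=O(n^{-1/3}\log^4n).\qedhere$$
\end{proof}

\subsection{Small clusters}
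\begin{lemma}\label{lem:small}
Let $X\in V$ and $1\le m\le n/20$, and let $q_m$ be the probability that $X$ lies in a cluster with exactly $m$ full cliques. Then $q_m\le(6/n)^m$. Moreover, $q_1\le(6/n)p_1$ and $q_2\le(6/n)^2(p_1+p_2)$.
\end{lemma}
\begin{proof}
Let $\Gamma=Q_1\cup\cdots\cup Q_m$ be such a cluster. Choose $Y_i\in Q_i-X$ in none of the other $Q_j$. There are at least $n/3$ choices for each $i$, and $\{Y_1,\ldots,Y_m\}$ is stable by Lemma \ref{lem:basic}(a). Replacing $\Gamma$ by this set gives a matroid $M'$ with $X\in\Phi_1(M')\cup\cdots\cup\Phi_m(M')$. It suffices to show that each $M'$ arises in at most $2^m$ ways.

Start with $B=\{X\}$. Take the first unused non-basis of $M'$ that has a neighbour in $B$, and its first such neighbour. As $B\subseteq\Gamma$, the non-basis is some $Y_i$. By Lemma \ref{lem:basic}(a), $Q_i$ is one of the two cliques that contain this edge. One bit tells us which. Add $Q_i$ to $B$ and repeat. Since $\Gamma$ is connected, we end with $B=\Gamma$, and this determines $M$.
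\end{proof}

\subsection{Large clusters}
In a large cluster we may be unable to give each full clique a representative of its own. Instead we choose the representatives while exploring the cluster. For a cluster $\Gamma$, let $\Gamma^*$ be the set of its vertices that lie in at most six full cliques. The {\em weight} of $\Gamma$ is
$$\mu(\Gamma):=\left\lceil\frac{|\Gamma^*|}{n}+\frac{|\Gamma|}{n\log n}\right\rceil.$$
A {\em seed} of $\Gamma$ is a nonempty set $B_0\subseteq\Gamma$ such that each vertex of $\Gamma\setminus B_0$ is deep or lies in $\Gamma^*$.

\begin{lemma}\label{lem:large}
Let $g\ge c_0\log n$ and $\mu\ge n/100$ be integers, and let $B_0\subseteq V$. The probability that $M$ has girth and cogirth at least $g$, and has a cluster of weight $\mu$ with seed $B_0$, is at most $g^{-\mu/1000}$.
\end{lemma}
\begin{proof}
We may assume that $g\le\min\{r,n-r\}+1$. Let $\Gamma$ be the cluster. To {\em close} a set $B\subseteq\Gamma$ is to add to it, as long as possible, any clique with fewer than $g$ vertices outside $B$. Such a clique meets $B$ and is full by Lemma \ref{lem:basic}(b), so $B$ stays inside $\Gamma$.

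{\em The exploration.} Start with $S=\emptyset$, and let $B$ be the closure of $B_0$. In each {\em round}, take the first vertex $X\in B$ that has not had a round, and go through the cliques containing $X$ in order. Whenever the current clique $Q$ is full and $Q\not\subseteq B$, perform a {\em step}: choose $Y\in Q\setminus B$ uniformly at random, add $Y$ to $S$, add all full cliques through $Y$ to $B$, and close $B$. Each step has at least $g$ choices. By Lemma \ref{lem:basic}(a), the set $S$ is stable and we end with $B=\Gamma$. We distinguish two cases.

{\em Some run has at most $\mu/400$ steps.} Put $s=\lfloor\mu/400\rfloor$. We can reconstruct $\Gamma$ from three pieces of data for each step: the number of its round, the position of $Y$ in $\partial X$, and the set of full cliques through $Y$. There are at most $|\Gamma|\le\mu n\log n$ rounds, so the non-decreasing sequence of round numbers can be chosen in at most $n^{2s}$ ways. The other data can be chosen in at most $n^2\cdot n^6$ ways per step, as $Y$ is deep or in $\Gamma^*$. So at most $n^{\mu/40}$ sets $\Gamma$ occur in this case.

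The $n$-colouring of $J$ shows that $\Gamma$ has at least $2^{|\Gamma|/n}$ stable subsets. As $J[\Gamma^*]$ has maximum degree less than $6n$, it also has at least $n^{\lfloor|\Gamma^*|/(6n)\rfloor}$ of them, by Lemma \ref{lem:count}. One of the two terms in the definition of $\mu(\Gamma)$ is at least $\mu/3$, so $\Gamma$ has at least $n^{\mu/20}$ stable subsets. We can replace $\Gamma$ by any of these. Hence a given such set is a cluster with probability at most $n^{-\mu/20}$, and this case has probability at most $n^{-\mu/40}$.

{\em Every run has more than $\mu/400$ steps.} Let $M'$ arise from $M$ by replacing $\Gamma$ by $S$. At the start of a step, call a clique {\em young} if it has at most six vertices in $B$. If the chosen vertex $Y$ is not deep, then the young full cliques through $Y$ other than $Q$ are the {\em surprises} of the step. For each step we record which of the two cliques containing $X$ and $Y$ is $Q$, whether $Y$ is deep, and if not, the list of surprises.

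We claim that $M'$ and this record determine the run, and hence $M$. At the end of the round of $X$, we have $K\cap\partial X\subseteq B$. So the vertices chosen in this round are exactly the non-bases of $M'$ that lie in $\partial X\setminus B$ at its start. The record gives their cliques $Q$, and thereby the order of the steps. If $Y$ is deep, then all cliques through $Y$ are full. If not, then $Y\in\Gamma^*$, and by Lemma \ref{lem:basic}(d) the full cliques through $Y$ are $Q$, the surprises, and those that are not young. This proves the claim.

Next we show that surprises are rare. Say that a step {\em exposes} a clique $Q'\ne Q$ if $Q'$ is young and full and meets $\Gamma^*\cap(Q\setminus B)$. An exposed clique becomes a surprise with conditional probability at most $2/g$. It gains a vertex in $B$ during the step, so it is exposed at most seven times. It has at most six vertices in $B_0$, and at most six deep vertices by Lemma \ref{lem:basic}(d), so it has at least $n/3$ vertices in $\Gamma^*$. There are at most $18|\Gamma^*|/n\le18\mu$ full cliques with this last property. The expected number of surprises is therefore at most $252\mu/g$, and with probability at least $1/2$ there are at most $504\mu/g$.

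Such runs with $s$ steps have at most $16^sn^{504\mu/g}\le16^s2^{504\mu/c_0}$ possible records, and each of these runs has probability at most $g^{-s}$. Summing over $M'$ and the records, the number of matroids in this case is at most
$$2m_{n,r}\,2^{504\mu/c_0}\sum_{s>\mu/400}(16/g)^s\le g^{-\mu/800}m_{n,r},$$
because $g\to\infty$. Adding the two cases proves the lemma.
\end{proof}

\subsection{Almost every matroid is tame}
A matroid in $\MM_{n,r}$ is {\em tame} if each of its clusters has at most $n/20$ full cliques.

\begin{theorem}\label{thm:tame}
Almost every matroid is tame.
\end{theorem}
\begin{proof}
The {\em shadow} of a circuit is the set of vertices of $J$ that contain it, and the shadow of a cocircuit is the set of vertices that avoid it. Each shadow lies in a single cluster.

Suppose first that $M$ is ordinary and has a circuit of size at most $r-3$ or a cocircuit of size at most $n-r-3$. Let $C_0$ be a smallest such circuit or cocircuit. Let $\Gamma$ be the cluster containing its shadow, let $\mu=\mu(\Gamma)$, and let $g$ be the minimum of the girth and the cogirth. Then $|\Gamma|\ge n^3/50$. If $g<n/10$, then $|C_0|=g$ and $|\Gamma|\ge3^{-g}|V|$. Since $g\ge c_0\log n$, we obtain in all cases that
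\begin{equation}\label{eq:mu}
\mu\ge n\qquad\text{and}\qquad\mu\ge2^{n-O(g)}.
\end{equation}

Say that a non-basis that is not deep is {\em owned} by its circuit and by its cocircuit, as in Lemma \ref{lem:basic}(c). A circuit or cocircuit is {\em heavy} if it owns at least $gn\log n$ vertices of $\Gamma$. At most $2\mu/g$ of them are heavy. Let $B_0\subseteq\Gamma$ be the union of their shadows and the shadow of $C_0$. By \eqref{eq:mu}, the number of possible sets $B_0$ for given $g$ and $\mu$ is at most
$$2^{n+1}\sum_{i\le2\mu/g}\binom{2^{n+1}}{i}\le2^{n+1}\left(\frac{e2^ng}{\mu}\right)^{2\mu/g}=2^{O(\mu)}.$$

We claim that $B_0$ is a seed. Suppose that $X\in\Gamma\setminus\Gamma^*$ is owned by a circuit $C$ and a cocircuit $D$. Put $a=r-|C|$ and $b=n-r-|D|$, so that $a+b\ge7$. By duality we may assume that $b\ge a$, and so $b\ge4$. Choose four of the $b$ elements of $\cl(X)\setminus X$. Bring them into the set one at a time, each time in exchange for an element of $X$ that lies in the circuit of the current set. Each set obtained spans $\cl(X)$, and so is owned by $D$. The first exchange can be made in $|C|$ ways, and each later one in at least $g-3$ ways. So $D$ owns at least $\binom b4|C|(g-3)^3/24$ vertices. As $|C|\ge n/5$ or $b\ge a\ge n/5$, this number is at least $n(g-3)^3/120\ge gn\log n$. Thus $D$ is heavy and $X\in B_0$, which proves the claim. By Lemma \ref{lem:large}, the case under consideration has probability at most
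$$\sum_{c_0\log n\le g\le n}\ \sum_{\mu\ge n}2^{O(\mu)}g^{-\mu/1000}=o(1).$$

Now suppose that $M$ has girth at least $r-2$ and cogirth at least $n-r-2$. By Lemma \ref{lem:basic}(c), each vertex of a cluster forms a seed by itself. Let $\Gamma$ be a cluster with more than $n/20$ full cliques. If some clique in $\Gamma$ consists of deep vertices, then $\Gamma$ contains all their neighbours, so $|\Gamma|\ge n^3/20$. Otherwise each of its cliques has at most six deep vertices, by Lemma \ref{lem:basic}(d). Among any $\lceil n/20\rceil$ of these cliques, each then has at least $n/3$ vertices of $\Gamma^*$ that lie in none of the others, so $|\Gamma^*|\ge n^2/60$. In both cases $\mu(\Gamma)\ge n/100$. By Lemma \ref{lem:large} with $g=\lceil n/3\rceil$, this has probability at most $2^n\sum_{\mu\ge n/100}(n/3)^{-\mu/1000}=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:girth}]
The shadow of a circuit of size at most $r-2$ contains at least $n-r+2$ full cliques. So a tame matroid has no such circuit, and dually it has no hyperplane of size at least $r+2$. By Lemmas \ref{lem:few} and \ref{lem:small},
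$$\Pr[M\text{ is tame and }X\in K\setminus W]\le\sum_{m\le n/20}q_m=O(\log^3n/n^2).$$
The last claim now follows from Markov's inequality.
\end{proof}

\section{\label{sec:insert}Inserting a circuit-hyperplane}
\subsection{Placements and cheap vertices}
In this section and the next, $N$ is a fixed sparse paving matroid of rank $k$ on a set $E$ of $\ell$ elements. We let $Z_0$ be a circuit-hyperplane of $N$, and $\HH$ the family of its other circuit-hyperplanes.

A {\em placement} $\pi=(A,\phi)$ consists of an injection $\phi:E\to[n]$ and an $(r-k)$-set $A\subseteq[n]\setminus\phi(E)$. For $H\subseteq E$, put $\pi(H):=A\cup\phi(H)$. The {\em window} of $\pi$ is the set of all $\pi(H)$ with $|H|=k$. A matroid $M\in\MM_{n,r}$ has an $N$-minor if and only if, for some placement, the non-bases in the window are exactly the images of the circuit-hyperplanes of $N$. A {\em copy} of a family of $k$-subsets of $E$ in a set $W\subseteq V$ is a placement that maps each member of the family into $W$.

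\begin{definition}[Cheap vertex]
A vertex $Z\in V$ is {\em cheap} in $M$ if
\begin{enumerate}[(C1)]
\item each cluster within distance $\ell$ of $Z$ has at most $\sqrt n$ full cliques;
\item the clusters that meet $\partial Z$ and have at least two full cliques have at most $n^{0.9}$ full cliques in total; and
\item at most $n^{0.9}$ vertices of $\Phi_2\cap\partial Z$ have both their dependent neighbours in $\partial Z$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:cheap}
In almost every matroid, all but at most $n^{-1.1}|V|$ vertices are cheap.
\end{lemma}
\begin{proof}
Fix $Z$. We estimate probabilities and expectations on the event that $M$ is tame. By Lemma \ref{lem:small}, (C1) fails with probability at most $n^{O(1)}(6/n)^{\sqrt n}$. By Lemmas \ref{lem:few} and \ref{lem:small}, the total in (C2) has expectation at most $n^2\sum_{2\le m\le n/20}mq_m=O(n^{-1/4})$. A vertex of $\Phi_2$ is counted in (C3) for at most four vertices $Z$, since its two dependent neighbours are non-adjacent. By symmetry, the number in (C3) thus has expectation at most $4p_2=O(n^{-1/4})$. So $M$ is tame and $Z$ is not cheap with probability $O(n^{-1.15})$. Now apply Markov's inequality and Theorem \ref{thm:tame}.
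\end{proof}

\subsection{The Insertion Lemma}
A {\em site} of $M$ is a cheap vertex of the form $\pi(Z_0)$, where $\pi$ is a copy of $\HH$ in $W(M)$.

\begin{lemma}[Insertion Lemma]\label{lem:insert}
There are at most $1.9^nm_{n,r}$ pairs $(M,Z)$ such that $M\in\MM_{n,r}$ has no $N$-minor and $Z$ is a site of $M$.
\end{lemma}
\begin{proof}
For each such pair, fix a copy $\pi$ with $\pi(Z_0)=Z$. None of the vertices $\pi(H)$ with $H\in\HH$ is equal or adjacent to $Z$. We construct a random matroid $M'$ by changing $K(M)$ as follows.
\begin{enumerate}
\item Remove each cluster that meets the window, other than the circuit-hyperplanes $\pi(H)$ with $H\in\HH$. Remove also each cluster that meets $\partial Z$ and has at least two full cliques. Let $R$ be the set of vertices removed.
\item The remaining clusters that meet $\partial Z$ avoid the window. They are circuit-hyperplanes, forming a set $I$, and single cliques $Q_1,\ldots,Q_j$. Remove $I$, and replace each $Q_i$ by a uniformly random vertex $Y_i\in Q_i\setminus\partial Z$.
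\item Add $Z$.
\end{enumerate}
By Lemma \ref{lem:components}, $M'$ is a matroid, and $\pi$ shows that it has an $N$-minor. Each outcome has probability at most $q^{-j}$, where $q=n/2-\sqrt n-1$. We now fix $M'$ and count the ways in which it can arise.

By (C1), $M$ and $M'$ differ only within distance $\ell+\sqrt n$ of $Z$. As $M$ has no $N$-minor, they differ in every window that exhibits an $N$-minor of $M'$. So there are $n^{O(\sqrt n)}$ possibilities for $Z$. By (C1) and (C2), $R$ is a union of $O(n^{0.9})$ clusters, each within distance $\ell$ of $Z$, which have $O(n^{0.9})$ full cliques in total. Listing the cliques of each cluster so that each one meets an earlier one, we find $n^{O(n^{0.9})}$ possibilities for $R$.

Let $M''$ arise from $M'$ by relaxing $Z$. Each $Q_i$ contains two vertices of $\Phi_1(M'')\cap\partial Z$ together with their dependent neighbour $Y_i$. A vertex and its dependent neighbour lie in only two cliques, so at most $|\partial Z|\le n^2/4$ cliques have this property. Hence there are at most $(n^2/4)^j/j!$ possibilities for $\{Q_1,\ldots,Q_j\}$.

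These choices determine the matroid $M_I$ obtained from $M$ by relaxing the members of $I$. The set $I$ is a matching in the bipartite graph $G:=\Phi_0(M_I)\cap\partial Z$. Since the $Q_i$ are distinct clusters of $M_I$, the $3j$ nodes of the paths $Q_i\cap\partial Z$ are distinct, and are isolated in $G$. An edge of $G\setminus I$ whose ends are both covered by $I$ is one of the vertices counted in (C3). So $I$ consists of an induced matching of $G$ and at most $n^{0.9}$ further edges. By Lemma \ref{lem:count}, there are at most $2^{o(n)}1.7^{n-3j}$ possibilities for $I$, and $I$ then determines $M$.

The probability of obtaining $M'$, summed over all pairs $(M,Z)$, is therefore at most
$$2^{o(n)}\sum_{j\ge0}\frac{(n^2/4)^j}{j!\,q^j}\,1.7^{n-3j}=2^{o(n)}\left(1.7\exp\Big(\frac{1}{2\cdot1.7^3}\Big)\right)^n\le1.9^n,$$
as $1.7\exp(1/9.826)<1.89$. Summing over $M'$ proves the lemma.
\end{proof}

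\section{\label{sec:minors}Minors of almost all matroids}
\subsection{Unavoidable families}
It remains to find many sites. All families below consist of $k$-subsets of $E$.

\begin{definition}[Unavoidable family]
A family $\FF$ is {\em unavoidable} if for each $\epsilon>0$ there is a $\delta>0$ such that, for all large $n$, each stable set $W$ of $J$ with $|W|\ge\epsilon|V|/n$ contains at least $\delta|V|n^{\ell-|\FF|}$ copies of $\FF$.
\end{definition}

\begin{definition}[Triangular family]
Let $H_0$ be a $k$-subset of $E$ and let $P\subseteq E$. A family is {\em triangular over $(H_0,P)$} if it can be ordered as $H_1,\ldots,H_t$ so that each $H_i\sd H_0$ has an element outside $P\cup\bigcup_{0<j<i}(H_j\sd H_0)$.
\end{definition}

\begin{lemma}\label{lem:triangular}
Let $\FF$ be triangular over $(H_0,P)$, and let $W\subseteq V$ be stable. Then at most $n^{\ell-|P|-|\FF|}$ copies $\pi=(A,\phi)$ of $\FF$ in $W$ have prescribed values of $\pi(H_0)$ and $\phi|_P$.
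\end{lemma}
\begin{proof}
Let $e_1,\ldots,e_t$ be the elements given by the definition, and choose $\phi$ on all other elements. We have $\pi(H_i)=\pi(H_0)\sd\phi(H_i\sd H_0)$. Once $\phi(e_1),\ldots,\phi(e_{i-1})$ are known, two values of $\phi(e_i)$ would give adjacent values of $\pi(H_i)$, so at most one is possible. Finally, $\phi$ and $\pi(H_0)$ determine $A$.
\end{proof}

\begin{theorem}\label{thm:criterion}
Suppose that $\HH$ is unavoidable, and that $\HH$ is triangular over $(Z_0,\emptyset)$ after omitting at most one member. Then almost every matroid has an $N$-minor.
\end{theorem}
\begin{proof}
By Theorems \ref{thm:girth} and \ref{thm:known}, almost every matroid has $|W|\ge c_0|V|/(2n)$. Then $W$ contains at least $\delta|V|n^{\ell-|\HH|}$ copies of $\HH$, for some fixed $\delta>0$. By Lemma \ref{lem:triangular}, these copies map $Z_0$ to at least $\delta|V|/n$ different vertices. By Lemma \ref{lem:cheap}, almost every matroid thus has at least $\delta|V|/(2n)\ge1.95^n$ sites. By the Insertion Lemma, the probability that $M$ has this many sites and no $N$-minor is at most $(1.9/1.95)^n$.
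\end{proof}

Families with at most one member are clearly unavoidable. We build larger ones by the following version of a standard deletion argument.

\begin{lemma}\label{lem:extend}
Let $\FF$ be unavoidable, let $H_0\in\FF$, and let $H\notin\FF$ be a $k$-subset of $E$. Suppose that $H\sd H_0$ is partitioned into sets $P$ and $P'$ of the same size $d\ge2$, such that $P'$ is disjoint from $H'\sd H_0$ for all $H'\in\FF$, and $\FF-H_0$ is triangular over $(H_0,P)$. Then $\FF+H$ is unavoidable.
\end{lemma}
\begin{proof}
Let $W$ and $\delta$ be as in the definition for $\FF$, and put $T=H_0\sd P=H\sd P'$. For $Y\subseteq[n]$, let $w(Y)$ be the number of $X\in W$ with $|X\sd Y|=d$. We first count the copies of $\FF$ with $w(\pi(T))<\eta n^{d-1}$. There are $O(|V|)$ choices for $\pi(T)$, fewer than $\eta n^{d-1}$ for $\pi(H_0)$, and at most $d!$ for $\phi|_P$. By Lemma \ref{lem:triangular}, there are then at most $n^{\ell-d-|\FF|+1}$ choices for the rest. The total is $O(\eta|V|n^{\ell-|\FF|})$, which is at most half of all copies if $\eta>0$ is a small enough constant.

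Take any of the other copies, and put $Y=\pi(T)$. As $W$ is stable, a given element lies in $X\sd Y$ for at most $n^{d-2}$ of the sets $X$ counted by $w(Y)$. So at least $\eta n^{d-1}/2$ of them have $X\sd Y$ disjoint from $\phi(E\setminus P')$. For such an $X$, redefine $\phi$ on $P'$ so that it maps $P'\cap T$ onto $Y\setminus X$ and $P'\setminus T$ onto $X\setminus Y$. The sizes match, because $|T\sd P'|=k$ and $|Y|-r=|T|-k$. Redefine $A$ as $Y\setminus\phi(T)$. The new placement maps $T$ to $Y$ and $H$ to $X$. It agrees with the old one on each $H'\in\FF$, since $H'\sd T$ avoids $P'$. So it is a copy of $\FF+H$, and each such copy arises at most $n^d$ times. This gives at least $(\delta\eta/4)|V|n^{\ell-|\FF|-1}$ copies.
\end{proof}

\subsection{Proof of Theorem \ref{thm:minor}}
Uniform matroids were settled in \cite{PvdP18}, so we assume that $N$ has a circuit-hyperplane. Note that $|H\sd H'|\ge4$ for any two circuit-hyperplanes. In each case, we verify the hypotheses of Theorem \ref{thm:criterion}.

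\begin{proof}[Proof of (i)]
Choose any $Z_0$, so that $|\HH|\le3$. Any two members of $\HH$ form a triangular family over $(Z_0,\emptyset)$: put last the one whose symmetric difference with $Z_0$ is larger, breaking ties arbitrarily.

Any two circuit-hyperplanes form an unavoidable family, by Lemma \ref{lem:extend} with an arbitrary halving of their symmetric difference. Given three, say $H_1,H_2,H_3$, let $L_i$ be the set of elements on which $H_i$ differs from both of the others. The $L_i$ are disjoint, and $H_i\sd H_j=L_i\cup L_j$. We may assume that $|L_1|\le|L_2|\le|L_3|$, so that $L_2\ne\emptyset$. Split $L_1\cup L_3$ into halves $P\supseteq L_1$ and $P'\subseteq L_3$. Then Lemma \ref{lem:extend} applies with $\FF=\{H_1,H_2\}$, $H_0=H_1$ and $H=H_3$.
\end{proof}

\begin{proof}[Proof of (ii)]
The ground set of $V_8$ is the union of four disjoint pairs $a,b,c,d$. Writing unions by juxtaposition, the circuit-hyperplanes are $ab$, $ac$, $ad$, $bc$ and $bd$. Take $Z_0=ac$. The sets $ab,bc,ad$ have symmetric differences $bc,ab,cd$ with $Z_0$, so in this order they are triangular over $(Z_0,\emptyset)$.

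The family $\FF=\{ab,ad,bd\}$ is unavoidable by the proof of (i). We add $H=bc$ by Lemma \ref{lem:extend}, with $H_0=ab$, $P=a$ and $P'=c$. The sets $bd,ad$ have symmetric differences $ad,bd$ with $H_0$. These avoid $P'$, and they show that $\FF-H_0$ is triangular over $(H_0,P)$.
\end{proof}

\begin{proof}[Proof of (iii)]
Order an acyclic family of circuit-hyperplanes as in the definition, and join each member after the first to the predecessor given there. This yields a tree in which the members containing any given element form a subtree. By rooting the tree elsewhere, we see that the order may be taken to start at any member $H_0$. Each later member has at least two elements that lie in no predecessor, and in particular not in $H_0$. So the other members are triangular over $(H_0,P)$ for every $P\subseteq H_0$.

By induction, such a family is unavoidable: if $H$ is its last member and $H_0$ is the predecessor joined to $H$, then Lemma \ref{lem:extend} applies with $P=H_0\setminus H$ and $P'=H\setminus H_0$.

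If all circuit-hyperplanes of $N$ form an acyclic family, let $Z_0$ be the last one. Then $\HH$ is acyclic, and is triangular over $(Z_0,\emptyset)$ by the first paragraph. If instead $k=3$ and $\HH$ is acyclic, then each member of $\HH$ has at least two elements in no predecessor, and at most one of these is in $Z_0$. So again $\HH$ is triangular over $(Z_0,\emptyset)$.
\end{proof}

\section{\label{sec:final}Final remarks}
\subsection{\label{sec:low}Matroids of low rank}
When the rank is small compared to $n$, there is room to insert all circuit-hyperplanes of $N$ at once. Let $s_{n,r}$ be the number of sparse paving matroids in $\MM_{n,r}$, which equals the number of stable sets of $J(n,r)$.

\begin{theorem}\label{thm:low}
For each sparse paving matroid $N$ there is an $\epsilon>0$ such that, if $n$ is large and $\log^2n\le r\le\epsilon n$, then at most $2^{-r}s_{n,r}$ sparse paving matroids in $\MM_{n,r}$ have no $N$-minor.
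\end{theorem}
\begin{proof}
Put $d=r(n-r)$. The bound on stable sets from \cite{BPvdP} (see also \cite[Section 2]{PvdP18}) states that $\log s_{n,r}\le|V|/(n-r+1)+O(|V|\log^2n/d)$ for $r\le n/2$. In our range this is $O(r|V|/d)$.

Let $\FF$ be the collection of stable sets whose matroids have no $N$-minor. For a placement $\pi$, let $R_\pi$ consist of its window and the neighbours of the images of the circuit-hyperplanes of $N$. Then $\theta:=|R_\pi|/|V|=O(d/|V|)$ does not depend on $\pi$, and each vertex lies in a fraction $\theta$ of the sets $R_\pi$. By Shearer's lemma \cite{CGFS} and symmetry, $\FF$ has at least $|\FF|^{1-\theta}\ge2^{-O(r)}|\FF|$ different traces on $V\setminus R_\pi$.

Adding the images of the circuit-hyperplanes to such a trace gives a stable set whose matroid has an $N$-minor. Every window exhibiting such a minor meets $R_\pi$, so each stable set arises from $n^{O(1)}$ placements. There are at least $|V|\ge\epsilon^{-r}$ placements. Hence $|\FF|\le n^{O(1)}2^{O(r)}\epsilon^rs_{n,r}$, where the implied constants depend only on $N$. Now choose $\epsilon$ small enough.
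\end{proof}

\subsection{The problem with $F_7$}
For $r$ near $n/2$ there are fewer than $2^n$ places for an insertion, and our bound on its cost is $1.9^n$. So we can afford only one. Sharper estimates alone would not yield the full conjecture. If the circuit-hyperplanes are a random half of a stable set of size close to $|V|/(n-r+1)$, then a typical vertex is adjacent to about $n/2$ members of that set, and clearing them costs a factor of about $2^{n/2}$. We do not know how to rule out that a typical matroid looks like this.

The Fano matroid $F_7$ is therefore beyond Theorem \ref{thm:criterion}. Any six of its lines include the four circuit-hyperplanes of an $M(K_4)$-restriction, and for odd $n$ the colour classes of \cite{GS} contain no copy of these four \cite{PvdP15a}. We regard $F_7$ as the natural next case of Conjecture \ref{conj:minor}.

\end{document}
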